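\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{claim}{Claim}
\newtheorem*{mainthm1}{Main Theorem 1}
\newtheorem*{mainthm2}{Main Theorem 2}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\spn}{span}

\title{The dimension of Weierstrass maps}
\author{Claude}
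\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a real expanding $k\times k$ matrix or an ergodic toral endomorphism, let $B$ be a contracting $d\times d$ matrix, and let $\phi:\R^k\to\R^d$ be smooth and periodic. We prove that the graph of $W(x)=\sum_{n\ge0}B^n\phi(A^nx)$ has equal Hausdorff and box dimensions, and we compute them. No non-degeneracy is assumed. If no eigenvalue of $A^{-1}$ is an algebraic integer, $\phi$ need only be Lipschitz. In general some smoothness is necessary. Over a hyperbolic automorphism of the two-torus, for scalar $W$ of H\"older exponent $\alpha$, the formula holds for all $C^r$ functions $\phi$ if $r>2-\alpha$, and fails for some if $r<2-\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \emph{Weierstrass maps}
\begin{equation}\label{eq:W}
W(x)=\sum_{n=0}^\infty B^n\phi(A^nx),\qquad x\in\R^k .
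\end{equation}
Here $\phi:\R^k\to\R^d$ is $\Z^k$-periodic and Lipschitz, $B\in GL_d(\R)$ has spectral radius less than one, and $A\in GL_k(\R)$ is of one of two types:
\begin{enumerate}
\item[(A1)] every eigenvalue of $A$ has modulus greater than one (the entries are arbitrary real numbers);
\item[(A2)] $A$ has integer entries, and no eigenvalue is a root of unity.
\end{enumerate}
The first type contains the classical Weierstrass function with any real base. The second contains the attracting tori of Kaplan, Mallet-Paret and Yorke \cite{KMY}. We fix a cube $I\subset\R^k$, write $\graph W$ for the graph over $I$, and let $\mu$ be the lift to the graph of normalized Lebesgue measure on $I$.

Ren and Shen \cite{RS24} found the dimension of the graph when $k=1$, $A$ is an integer, $B$ is scalar and $\phi$ is analytic. In their case dimension is lost only through Lipschitz projections of $W$. In general a projection can be Lipschitz in some directions only, and different degeneracies can matter at different scales.

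Call $(K,U)$ a \emph{Lipschitz pair} if $K<\R^k$ is an $A$-invariant subspace, $U<\R^d$ is a $B$-invariant subspace, and for some $C$,
$$\dist\big(W(x+v)-W(x),\,U\big)\le C|v|\qquad\text{for all }x\in\R^k,\ v\in K.$$
For $\chi\ge0$, let $F_\chi$ be the sum of the generalized eigenspaces of $A$ with eigenvalues of modulus $>e^{\chi}$. Let $N_\chi$ be the sum of those of $B$ with eigenvalues of modulus $<e^{-\chi}$. For a quotient $E$ of two $A$-invariant subspaces put $\ell(E)=\log|\det A|_E|$. For a quotient $E$ of two $B$-invariant subspaces put $\ell(E)=-\log|\det B|_E|$. Define
\begin{equation}\label{eq:h}
h(\chi)=\min\big\{\ell(F_\chi/K)+\ell(U/N_\chi)\;:\;(K,U)\text{ a Lipschitz pair},\ K\subset F_\chi,\ U\supset N_\chi\big\}.
\end{equation}
This is a step function which vanishes near $0$ and near $\infty$.

\begin{mainthm1}
Suppose that $\phi$ is $C^\infty$, or that $\phi$ is Lipschitz and no eigenvalue of $A^{-1}$ is an algebraic integer. Then
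\begin{equation}\label{eq:main}
\dim_H\graph W=\dim_B\graph W=D:=k+\int_0^\infty\frac{h(\chi)}{\chi^2}\,d\chi,
\end{equation}
and $\mu$ is exact dimensional of dimension $D$.
\end{mainthm1}

\begin{remark}
The pairs $(0,N_\chi)$ and $(F_\chi,\R^d)$ always compete in \eqref{eq:h}. On their own they give the affinity, or Lyapunov, dimension. The other pairs can be read off from Fourier coefficients. Let $T$ be the transpose of $A$, extend $\hat\phi$ by zero outside $\Z^k$, and put
\begin{equation}\label{eq:ct}
c_t=\sum_{n\in\Z}B^{-n}\hat\phi(T^nt).
\end{equation}
By Lemma \ref{lem:pairs}, invariant subspaces $K\subset F_\chi$ and $U\supset N_\chi$ form a Lipschitz pair exactly when $c_t$ vanishes modulo $U$ for every $t\in\Z^k$ not orthogonal to $K$.
\end{remark}

The second alternative in Main Theorem 1 covers every expanding integer matrix, but no toral automorphism. Our next result shows that this is not a defect of the proof, and finds the critical smoothness in the basic example.

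\begin{mainthm2}
Let $A\in SL_2(\Z)$ have eigenvalues $b>1$ and $1/b$. Let $d=1$ and $B=\lambda=b^{-\alpha}$ with $0<\alpha<1$.
\begin{enumerate}
\item[(i)] If $\phi$ is $C^r$ with $r>2-\alpha$, then either $W$ is Lipschitz, or
$$\dim_H\graph W=\dim_B\graph W=\dim\mu=3-\alpha.$$
\item[(ii)] For every $r<2-\alpha$ there is a $C^r$ function $\phi$ such that
$$\dim_H\graph W<\dim_B\graph W=3-\alpha .$$
Moreover, $\phi$ can be chosen so that $\mu$ is carried by a set of Hausdorff dimension as close to $2$ as we wish.
\end{enumerate}
\end{mainthm2}

We do not decide the case $r=2-\alpha$. Nor do we decide whether Lipschitz regularity is enough when $k=1$ and $1/A$ is an algebraic integer.

\medskip
{\bf Some applications.} For scalar matrices the formula is a minimum over the ways of splitting the frequencies into two classes.

\begin{corollary}\label{cor1}
In Main Theorem 1, let $A=b\,\mathrm{Id}$ with $b>1$ real and $B=b^{-\alpha}\mathrm{Id}$ with $0<\alpha<1$. Then
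$$D=k+(1-\alpha)\min_{\mathcal T\subset\Z^k\setminus\{0\}}\Big\{\dim\spn\{\mathrm{Re}\,c_t,\mathrm{Im}\,c_t:t\in\mathcal T\}+\frac1\alpha\dim\spn\big(\Z^k\setminus\mathcal T\big)\Big\}.$$
\end{corollary}

For $k=1$ this is the formula of \cite{RS24}, now for every real base. For $k>1$ intermediate splittings occur. Take
$$\phi(x_1,x_2)=\big(\cos2\pi x_1,\ \sin2\pi x_1,\ \cos2\pi x_2+\cos2\pi(x_1+x_2)\big).$$
No non-zero projection of $W$ is Lipschitz, and $W$ is not Lipschitz along any direction. Yet for $\alpha>1/2$ the minimum is $1+1/\alpha$, which is below both $3$ and $2/\alpha$.

The next application concerns the Kaplan--Yorke formula. The Lyapunov dimension of a linear map with exponents $\kappa_1\ge\kappa_2\ge\cdots$ is $j+(\kappa_1+\dots+\kappa_j)/|\kappa_{j+1}|$, where $j$ is the largest index with $\kappa_1+\dots+\kappa_j\ge0$. It is $j$ if no exponent remains.

\begin{corollary}\label{cor2}
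Let $A\in GL_k(\Z)$ be hyperbolic with irreducible characteristic polynomial, and let $\phi$ be $C^\infty$. Let $U_\phi$ be the span of the real and imaginary parts of the $c_t$, $t\in\Z^k\setminus\{0\}$. Consider the diffeomorphism
$$(x,y)\mapsto\big(A^{-1}x,\;By+\phi(A^{-1}x)\big)$$
of $\T^k\times\R^d$. The Hausdorff and box dimensions of its attractor, and the dimension of its physical measure, all equal the Lyapunov dimension of $A^{-1}\oplus B|_{U_\phi}$. In particular the Kaplan--Yorke formula holds when $U_\phi=\R^d$.
\end{corollary}

\medskip
{\bf Historical remarks.}
Let first $k=d=1$, $A=b$ and $B=\lambda\in(1/b,1)$. Mandelbrot \cite{Man} conjectured that the graph has Hausdorff dimension $2+\log_b\lambda$ when $\phi(x)=\cos2\pi x$. The box dimension was found in \cite{KMY}, and for all Lipschitz $\phi$ by Hu and Lau \cite{HL}. Early lower bounds for the Hausdorff dimension are in \cite{MW,PU}. For integer $b$, Ledrappier \cite{Led} reduced the problem to the dimension of a projected measure. Bara\'nski, B\'ar\'any and Romanowska \cite{BBR} then proved the conjecture for $\lambda$ near one, and Shen \cite{Shen} for all $\lambda$.

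Using the entropy methods of \cite{Hoc14,BHR}, Ren and Shen \cite{RS21} showed, for integer $b$ and analytic $\phi$, that $W$ is analytic or has the conjectured dimension. They treated vector-valued $\phi$ in \cite{RS24}. Li, Pan, Tong and Xu \cite{LPTX} extended the scalar theorem to $C^r$ functions, $r>1$. Non-integer bases were reached recently, by Iuzhakov for the cosine with arbitrary phases (see the account in \cite{Liu}) and by Liu \cite{Liu} for analytic scalar $\phi$. The dimension formulas for the series \eqref{eq:W} in these papers are special cases of Main Theorem 1.

For scalar $W$ over a hyperbolic automorphism of $\T^2$, the box dimension was computed in \cite{KMY}; see \cite{DGGJ} for nonlinear versions. Main Theorem 2 addresses the Hausdorff dimension of these tori. Random vector-valued series are studied in \cite{LZ}.

\medskip
{\bf Organization.} In \S\ref{sec:main} we state Theorems A and B, and deduce Main Theorem 1, Main Theorem 2(i) and the corollaries. Basic facts on entropy are collected in \S\ref{sec:entropy}. The central argument is in \S\ref{sec:periods}. Theorem A is proved in \S\ref{sec:A}, Theorem B in \S\ref{sec:B}, and Main Theorem 2(ii) in \S\ref{sec:example}.

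\section{Main findings}\label{sec:main}

\subsection{Main findings}
Write $e(u)=e^{2\pi iu}$. Let $M=\sum_{n\in\Z}T^n\Z^k$, viewed as a countable discrete group. Let $\Omega=\mathrm{Hom}(M,\R/\Z)$ be its compact dual, with Haar probability measure $d\omega$. A vector $x\in\R^k$ defines the point $t\mapsto t\cdot x$ of $\Omega$, which we also denote by $x$. These points are dense. Let $\tau$ be the automorphism $\omega\mapsto\omega\circ T$, and let $\omega_n\in\T^k$ be the restriction of $\tau^n\omega$ to $\Z^k$. Each $\omega_n$ is uniformly distributed, and
$$\tau(\omega+x)=\tau\omega+Ax,\qquad(\omega+x)_n=\omega_n+A^nx .$$
Call $\theta\in\Omega$ \emph{stable} if $\tau^n\theta\to0$ as $n\to+\infty$. Stable points form a subgroup. We write $\Delta_\theta f=f(\cdot+\theta)-f$.

\begin{definition}
We say that $\phi$ satisfies the condition {\rm(S)} if for each $t\in M\setminus\{0\}$ there are a stable $\theta$ and an integer $j\ge1$ such that $\theta(t)\ne0$ and
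$$\sum_{n\ge0}\|B^n\|\,\|A^n\|\,\Lip\big(\Delta_{\theta_n}^j\phi\big)<\infty.$$
\end{definition}

Fix $\chi>0$ and a $B$-invariant subspace $N\supset N_\chi$. Put $F=F_\chi$ and $Q=\R^d/N$. The operator norms on these spaces satisfy
\begin{equation}\label{eq:rough}
\sum_{n\ge0}\|B^{-n}\|_Q\,\|A^{-n}\|_F<\infty .
\end{equation}
Hence the \emph{Weierstrass cocycle}
\begin{equation}\label{eq:Z}
Z(\omega,x)=\sum_{n\in\Z}B^n\big(\phi(\omega_n+A^nx)-\phi(\omega_n)\big)\in Q
\end{equation}
is continuous on $\Omega\times F$. It satisfies
\begin{gather}
Z(\omega,x+x')=Z(\omega,x)+Z(\omega+x,x'),\qquad Z(\tau\omega,Ax)=B^{-1}Z(\omega,x),\label{eq:coc}\\
Z(x,v)=W(x+v)-W(x)+O(|v|)\mod N\qquad(x\in\R^k,\ v\in F).\label{eq:ZW}
\end{gather}

On each vector space that occurs we fix a Euclidean structure and a grid of unit cubes, and we let $[y]$ be the cube containing $y$. Let $\omega$ be Haar distributed, let $X$ be independent of $\omega$ and uniform on the unit cube $\mathcal C$ of $F$, and put $Y=Z(\omega,X)$. Let $H_n$ be the Shannon entropy of $[B^{-n}Y]$ conditional on $\omega$. We shall see in \S\ref{sec:entropy} that
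$$\fh(Q)=\lim_{n\to\infty}H_n/n$$
exists.

\begin{thmA}
If $\phi$ satisfies {\rm(S)}, then there is a Lipschitz pair $(K,U)$ with $K\subset F$, $U\supset N$ and $\fh(Q)\ge\ell(F/K)+\ell(U/N)$.
\end{thmA}

{\bf The ideas of Theorem A.}
The cocycle defines an action of $F$ on $\Omega\times Q$ that preserves an infinite measure. Let $V$ be the group of translations of $Q$ that fix all its invariant functions. This is Schmidt's group of periods, or essential values \cite{Sch}, and self-similarity forces it to be a subspace. If $V\ne0$, an ergodic theorem shows that the entropy along $V$ is full, and we pass to $Q/V$.

If $V=0$, the invariant functions give a measurable pattern on $Q$ which has no periods, so that one can locate oneself by looking at it. For stable $\theta$, the patterns attached to $\omega$ and $\omega+\theta$ look alike at most small scales. It follows that $Z(\omega,X)$ determines $Z(\omega+\theta,X)$ up to negligible entropy. Suitable combinations of these translates are Lipschitz in $X$ and recover $X$ modulo a subspace $K$. So no entropy is lost transversally to $K$.

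The argument uses neither an inverse theorem for entropy nor exponential separation. Several ingredients come from earlier work. The two-sided series goes back to \cite{KMY,MW}. The group $\Omega$, and translations along its contracting directions, are used in \cite{Liu} for $k=1$. The induction on saturated subspaces follows \cite{Hoc15,RS24}. Two nearby projections of equal dimension are compared, by means of sumset estimates, in \cite{Wu,LPTX}. The name ``invariance principle'' is borrowed from the theory surveyed in \cite{Led26}.

\begin{thmB}
For every Lipschitz $\phi$ we have $\overline{\dim}_B\graph W\le D$. If $\fh(\R^d/N_\chi)\ge h(\chi)$ for every $\chi>0$, then the lower local dimension of $\mu$ is at least $D$ almost everywhere.
\end{thmB}

{\bf The ideas of Theorem B.}
Examine the graph at resolution $e^{-s}$ while applying the dynamics. At time $n$, the coordinates still visible are those with exponent below $\chi=s/n$, and one step reveals about $\ell(F_0/F_\chi)+h(\chi)$ units of information. Summing over $n$ gives \eqref{eq:main}, which has the shape of the Ledrappier--Young formula \cite{LY}. The lower bound is an anisotropic form of the counting argument in \cite[\S3]{Liu}, related to the local entropy averages of \cite{HS}. The upper bound rests on the fact that the minimizers in \eqref{eq:h} can be chosen nested.

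\subsection{Proof of Main Theorems 1 and 2(i)}
If $t\in M$ and $t\cdot v=1$ for some $v\in F$, then $|T^nt|^{-1}\le|v|\,\|A^{-n}\|_F$. Since $|\hat\phi(u)|\le C/|u|$, the series \eqref{eq:ct} then converges in $Q\otimes\mathbb C$ by \eqref{eq:rough}. We have $c_{Tt}=Bc_t$, and
\begin{equation}\label{eq:Fourier}
\int Z(\omega,x)\,e(-\omega(t))\,d\omega=\big(e(t\cdot x)-1\big)c_t .
\end{equation}
The left side is zero if $t\perp F$.

\begin{lemma}\label{lem:pairs}
For invariant subspaces $K\subset F$ and $U\supset N$, the following are equivalent:
\begin{enumerate}
\item[(i)] $(K,U)$ is a Lipschitz pair;
\item[(ii)] $Z(\omega,v)\in U/N$ for all $\omega\in\Omega$ and $v\in K$;
\item[(iii)] $c_t\in(U/N)\otimes\mathbb C$ for every $t\in M$ not orthogonal to $K$.
\end{enumerate}
In {\rm(iii)} it suffices to consider $t\in\Z^k$.
\end{lemma}

\begin{proof}
By \eqref{eq:Fourier}, (ii) is equivalent to (iii). By \eqref{eq:ZW}, (ii) implies (i). Assume (i). By \eqref{eq:ZW} and density, $\dist(Z(\omega,v),U/N)\le C|v|$ for all $\omega$ and all $v\in K$. Apply this to $Z(\omega,v)=B^{-n}Z(\tau^{-n}\omega,A^{-n}v)$ and let $n\to\infty$. By \eqref{eq:rough} we get (ii). The last assertion holds because $c_{Tt}=Bc_t$, and $c_t=0$ when the $T$-orbit of $t$ misses $\Z^k$.
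\end{proof}

\begin{lemma}\label{lem:S}
The hypotheses of Main Theorem 1, or those of Main Theorem 2(i), imply {\rm(S)}.
\end{lemma}

\begin{proof}
Let $t\in M\setminus\{0\}$. The rational span of $M$ is a finitely generated module over the principal ideal domain $R=\Q[u,u^{-1}]$, with $u$ acting as $T$. It is thus a direct sum of copies of $R$ and of modules $R/(p^i)$, where $p$ is the minimal polynomial of an eigenvalue of $A$. A non-zero element of $R$ survives in $R/((u-2)^i)$ for large $i$. So some module homomorphism to some $R/(p^i)$ does not kill $t$, where $p$ is as above or $p=u-2$.

A root $a$ of $p$ is neither zero nor a root of unity. By the product formula and Kronecker's theorem, $\Q(a)$ has a completion $\mathbb K$ in which $|a|<1$. If $1/a$ is not an algebraic integer, $\mathbb K$ can be taken non-archimedean. The substitution $u\mapsto a+z$ embeds $R/(p^i)$ in $\mathbb K[z]/(z^i)\cong\mathbb K^i$. We obtain an additive map $\psi:M\to\mathbb K^i$ such that $\psi(t)\ne0$, and $\psi(T^ns)\to0$ exponentially fast for each $s\in M$.

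Let $\theta$ be the composition of $\psi$ with a continuous character of $\mathbb K^i$ that does not kill $\psi(t)$. Then $\theta$ is stable and $|\theta_n|\le Ce^{-cn}$ for some $c>0$. If $\phi$ is smooth, then $\Lip(\Delta_{\theta_n}^j\phi)\le C_j|\theta_n|^j$, and a large $j$ works. If $\mathbb K$ is non-archimedean, the character is trivial near zero. Then $\theta_n=0$ for large $n$, and $j=1$ works.

In Main Theorem 2(i) we have $\Omega=\T^2$, and we may assume $r\le2$. Take $\theta$ on the stable line through $0$, which is dense, and take $j=1$. The $n$-th term in (S) is $O(b^{n(2-\alpha-r)})$.
\end{proof}

\begin{proof}[Proof of Main Theorems 1 and 2(i)]
By Lemma \ref{lem:S} and Theorem A, the hypothesis of Theorem B holds. The lower local dimension of $\mu$ is therefore at least $D$ almost everywhere, so $\dim_H\graph W\ge D$. The upper local dimension is almost everywhere at most $\overline{\dim}_B\graph W\le D$. This proves \eqref{eq:main} and exact dimensionality.

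In Main Theorem 2, $W$ is always Lipschitz along the stable direction. If it is not Lipschitz along the unstable one, then $h=\alpha\log b$ on $[\alpha\log b,\log b)$ and $h=0$ elsewhere. Thus $D=3-\alpha$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
In Corollary \ref{cor1}, $h$ is constant on $[\alpha\log b,\log b)$ and vanishes elsewhere. Hence $D=k+(1-\alpha)\min\{\dim U+\alpha^{-1}\operatorname{codim}K\}$, the minimum being over Lipschitz pairs. Now apply Lemma \ref{lem:pairs}.

In Corollary \ref{cor2} the attractor is the graph of $W$ over $\T^k$, and the physical measure is the lift of Haar measure. Every non-zero $t\in\Z^k$ is cyclic for $T$, so it is orthogonal to no invariant $K\ne0$. By Lemma \ref{lem:pairs},
$$h(\chi)=\min\{\ell(F_\chi),\ \ell(U_\phi/(U_\phi\cap N_\chi))\}.$$
Let $\Lambda(\chi)$ be the sum of those $|\kappa_i|\le\chi$ for which $\kappa_i$ is a negative exponent of $A^{-1}\oplus B|_{U_\phi}$. The sum of the positive exponents is $\ell(F_0)$, since $|\det A|=1$. Also $\int_0^\infty\ell(F_0/F_\chi)\chi^{-2}d\chi=\dim F_0$. Therefore
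$$D=k-\dim F_0+\int_0^\infty\min\{\ell(F_0),\Lambda(\chi)\}\,\chi^{-2}d\chi,$$
which is the Lyapunov dimension.
\end{proof}

\section{Equidistribution and entropy}\label{sec:entropy}

\subsection{Equidistribution}
\begin{lemma}\label{lem:equi}
The automorphism $\tau$ is mixing. For each $m\ge1$ and Lebesgue almost every $x\in\R^k$, the sequence $(\tau^{mj}x)_{j\ge0}$ is equidistributed in $\Omega$.
\end{lemma}

\begin{proof}
Every $t\in M\setminus\{0\}$ has a non-zero component in the expanding subspace of $T$. Under (A1) this is clear. Under (A2), if it failed, the minimal polynomial of $T$ on the cyclic subspace of the rational vector $t$ would be monic, integral, and have all its roots in the closed unit disc. They would be roots of unity by Kronecker's theorem.

Hence $|T^it-T^jt|\to\infty$ as $|i-j|\to\infty$, uniformly in $i,j\ge0$. This gives mixing. It also shows that the integral of $|J^{-1}\sum_{j<J}e(T^{mj}t\cdot x)|^2$ against a Fej\'er kernel on $\R^k$ is $O(1/J)$. So these averages tend to zero almost everywhere along the squares, and hence along all integers. Weyl's criterion applies.
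\end{proof}

\subsection{Entropy}
Until the end of \S\ref{sec:A}, all entropies are conditional on $\omega$, and $C$ denotes constants independent of the levels $m,n$. For a random vector $S$ in $Q$, or in a quotient of $Q$, write $S_{(n)}=[B^{-n}S]$. Write $X_{(n)}=[A^nX]$, and similarly in quotients of $F$. Thus $H_n=H(Y_{(n)})$.

We say that $S$ \emph{leaves $J$ choices} for $S'$ if $S'$ can take at most $J$ values once $\omega$ and $S$ are known. Then $H(S'|S)\le\log J$. If $S$ leaves $J$ choices on an event $\mathcal A$ and $J'$ choices off it, then
\begin{equation}\label{eq:choices}
H(S'|S)\le\log2+\log J+\mathbb P(\mathcal A^c)\log J'.
\end{equation}
We use the following facts freely.
\begin{itemize}
\item For $m\ge0$, $S_{(n+m)}$ leaves $C$ choices for $S_{(n)}$, since $\|B^m\|\le C$.
\item $S_{(n)}$ leaves $Ce^{m\ell(Q)}$ choices for $S_{(n+m)}$, by comparing volumes.
\item $X_{(n)}$ leaves $C$ choices for $Y_{(n)}$, because \eqref{eq:coc} gives
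\end{itemize}
\begin{equation}\label{eq:zoom}
Z(\omega,x+A^{-n}x')=Z(\omega,x)+B^nZ\big(\tau^n(\omega+x),x'\big).
\end{equation}

\begin{lemma}\label{lem:super}
For $m,n\ge1$ we have $H(Y_{(n+m)}|X_{(n)})\ge H_m-C-Cm\|A^{-n}\|_F$. The limit $\fh(Q)$ exists.
\end{lemma}

\begin{proof}
The cells $x+A^{-n}\mathcal C$ of $X_{(n)}$ that are not contained in $\mathcal C$ have total probability at most $C\|A^{-n}\|_F$. On each other cell, the entropy of $Y_{(n+m)}$ is at least $H_m-C$. This follows from \eqref{eq:zoom}, since $\tau^n(\omega+x)$ is Haar distributed. As $H_m\le Cm$, the inequality holds. Next,
$$H_{n+m}-H_n\ge H(Y_{(n+m)}|Y_{(n)})-C\ge H(Y_{(n+m)}|X_{(n)})-C.$$
Hence $\liminf_nH_n/n\ge(H_m-C)/m$ for every $m$, and the limit exists.
\end{proof}

\section{Periods and an invariance principle}\label{sec:periods}

\subsection{The periods of the cocycle}
The maps
$$R_x(\omega,y)=(\omega+x,\;y+Z(\omega,x)),\qquad x\in F,$$
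form an action of $F$ on $\Omega\times Q$ preserving $d\omega\,dy$. Let $\mathcal I$ be the space of real functions $f\in L^\infty(\Omega\times Q)$ with $f\circ R_x=f$ almost everywhere for each $x$.

\begin{lemma}\label{lem:Psi}
There are a $B$-invariant subspace $V<Q$, a separable metric space $(\mathcal X,\mathrm d)$ with a continuous action $(\sigma_v)_{v\in Q}$, and a measurable map $\Psi:\Omega\to\mathcal X$, such that:
\begin{enumerate}
\item[(a)] $\Psi(\omega+x)=\sigma_{Z(\omega,x)}\Psi(\omega)$ for almost every $(\omega,x)\in\Omega\times F$;
\item[(b)] the stabilizer of $\Psi(\omega)$ is $V$ for almost every $\omega$;
\item[(c)] for $f\in\mathcal I$ and $v\in V$, we have $f(\omega,y+v)=f(\omega,y)$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The unit ball of $\mathcal I$ is weak-$*$ compact and metrizable. It is preserved by mollification in $y$. By \eqref{eq:coc}, it is also preserved by the map $f\mapsto f(\tau\omega,B^{-1}y)$ and its inverse. It therefore contains a countable weak-$*$ dense family $(f_i)$, permuted by that map, whose members are continuous in $y$.

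Let $\mathcal X$ be the space of continuous maps $Q\to\R^{\mathbb N}$ with locally uniform convergence. Put $(\sigma_vg)(y)=g(y-v)$ and $\Psi(\omega)=(f_i(\omega,\cdot))_i$. Then (a) holds by Fubini's theorem. The stabilizer $P(\omega)$ of $\Psi(\omega)$ is a closed subgroup of $Q$, and
$$P(\omega)=B\,P(\tau\omega).$$

Let $\rho(\omega)\in(0,\infty]$ be the distance between the identity component of $P(\omega)$ and the rest of $P(\omega)$. Then $\rho(\omega)\le\|B^n\|\rho(\tau^n\omega)$ for all $n\ge0$. By Poincar\'e recurrence, $\rho=\infty$ almost everywhere. Thus $P(\omega)$ is a subspace, and its dimension $j$ is constant by ergodicity.

If $j>0$, the line $\bigwedge^jP(\omega)$ is recurrent under $\bigwedge^jB^{-1}$. By the Jordan normal form, it lies in the span of the complex eigenvectors whose eigenvalues have one particular modulus. By ergodicity this modulus is constant. On the projectivization of that span, $\bigwedge^jB^{-1}$ is an isometry for a suitable metric. The distance between the lines attached to $\omega$ and $\omega'$ is then invariant under $\tau\times\tau$. Since $\tau$ is mixing, this distance is constant almost everywhere, and so it is zero.

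Hence $P(\omega)$ equals a fixed $B$-invariant subspace $V$ almost everywhere, which is (b). Finally (c) holds for the $f_i$, and passes to weak-$*$ limits.
\end{proof}

\subsection{Entropy is full along the periods}
\begin{proposition}\label{prop:sat}
$\fh(Q)\ge\ell(V)+\fh(Q/V)$.
\end{proposition}

\begin{proof}
Let $\xi$ be uniform on the unit ball of $Q$, with density $\rho$, and let $\zeta$ be uniform on the unit cube of $V$. Take $\omega,X,\xi,\zeta$ independent.

For $v\in V$, the function $g(\omega,y)=\rho(y)-\rho(y+v)$ annihilates $\mathcal I$, by Lemma \ref{lem:Psi}(c). By the Hahn--Banach theorem, $g$ is an $L^1$ limit of finite sums of functions $u-u\circ R_x$, with $u\in L^1$ and $x\in F$. The sets $A^n\mathcal C$ form a F\o lner sequence in $F$. Therefore
$$\Big\|\int_{\mathcal C}g\circ R_{A^nx}\,dx\Big\|_{L^1}\longrightarrow0 .$$
After the change of variable $y\mapsto-y$, this says that the laws of
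$$\big(\omega,\;Z(\omega,A^nX)+\xi\big)\quad\text{and}\quad\big(\omega,\;Z(\omega,A^nX)+\xi+v\big)$$
become close in total variation. By dominated convergence, the same is true for the random vector $v=B^{-m}\zeta$, with $m$ fixed. Replace $n$ by $n+m$ and rescale by \eqref{eq:coc}. We find that, for
$$S=Y+B^{n+m}\xi,\qquad S'=S+B^n\zeta,$$
the total variation distance between the laws of $(\omega,S)$ and $(\omega,S')$ tends to zero as $n\to\infty$.

For large $n$, these laws can thus be coupled, with the same $\omega$, so that $S=S'$ with probability at least $1-1/m$. Condition on whether this happens. Since level $n$ leaves at most $Ce^{m\ell(Q)}$ choices for level $n+m$, we get
$$H(S_{(n+m)}|S_{(n)})\ge H(S'_{(n+m)}|S'_{(n)})-C .$$
At the levels $n$ and $n+m$, each of $S$ and $Y$ leaves $C$ choices for the other. Also $X_{(n)}$ leaves $C$ choices for $S'_{(n)}$. Hence
$$H_{n+m}-H_n\ge H(S'_{(n+m)}|X_{(n)})-C .$$
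Let $\bar Y$ be the image of $Y$ in $Q/V$. Then $S'_{(n+m)}$ leaves $C$ choices for $\bar Y_{(n+m)}$, and the latter is a function of $(\omega,X)$. The chain rule gives
$$H(S'_{(n+m)}|X_{(n)})\ge H(\bar Y_{(n+m)}|X_{(n)})+H(S'_{(n+m)}|X,\xi)-C .$$
By Lemma \ref{lem:super} for $Q/V$, the first term is at least $H(\bar Y_{(m)})-C$ for large $n$. The second is at least $m\ell(V)-C$, because $B^{-m}\zeta$ has density at most $e^{-m\ell(V)}$ on $V$. Thus $m\fh(Q)\ge H(\bar Y_{(m)})+m\ell(V)-C$. Divide by $m$ and let $m\to\infty$.
\end{proof}

\subsection{The invariance principle}
\begin{proposition}\label{prop:inv}
Suppose that $V=0$. Let $\theta$ be stable and put $Y'=Z(\omega+\theta,X)$. For every $\eps>0$, every sufficiently large $L$, and then every sufficiently large $n$,
$$H(Y'_{(n)}\,|\,Y_{(n+L)})\le\eps n .$$
\end{proposition}

\begin{proof}
Fix $m\ge1$, and let $R$ be the diameter of the unit cube of $Q$. By Lusin's theorem there is a compact set $E\subset\Omega$, of measure greater than $1-1/m$, on which $\Psi$ is continuous and its values have trivial stabilizer. Since $\Psi(E)$ is compact, there is $\delta>0$ such that
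\begin{equation}\label{eq:aper}
g\in\Psi(E),\quad|v|\le R,\quad\mathrm d(g,\sigma_vg)\le3\delta\quad\Longrightarrow\quad|B^{-m}v|\le1 .
\end{equation}
For every large $L$ we also have
\begin{equation}\label{eq:cont}
g\in\Psi(E),\quad|B^{-L}v|\le R\quad\Longrightarrow\quad\mathrm d(g,\sigma_vg)\le\delta .
\end{equation}

Put $\tilde\omega=\tau^n(\omega+X)$ and $\tilde\omega'=\tilde\omega+\tau^n\theta$. Both are Haar distributed. By Lemma \ref{lem:Psi}(a) and \eqref{eq:coc}, almost surely
\begin{equation}\label{eq:pattern}
\Psi(\tilde\omega)=\sigma_{B^{-n}Y}\Psi(\tau^n\omega),\qquad\Psi(\tilde\omega')=\sigma_{B^{-n}Y'}\Psi(\tau^n(\omega+\theta)).
\end{equation}
Let $\mathcal A$ be the event that \eqref{eq:pattern} holds and $\tilde\omega,\tilde\omega'\in E$. Its probability exceeds $1-2/m$. Since $\tau^n\theta\to0$ and $\Psi$ is uniformly continuous on $E$, for large $n$ we have $\mathrm d(\Psi(\tilde\omega),\Psi(\tilde\omega'))\le\delta$ on $\mathcal A$.

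Fix $\omega$. Consider two values of $X$, indexed by $1$ and $2$, for which $\mathcal A$ occurs and which give the same $Y_{(n+L)}$ and the same $Y'_{(n)}$. By \eqref{eq:pattern} and \eqref{eq:cont}, $\mathrm d(\Psi(\tilde\omega_1),\Psi(\tilde\omega_2))\le\delta$. Hence $\mathrm d(\Psi(\tilde\omega'_1),\Psi(\tilde\omega'_2))\le3\delta$. On the other hand $\Psi(\tilde\omega'_2)=\sigma_v\Psi(\tilde\omega'_1)$, where $v=B^{-n}(Y'_2-Y'_1)$ and $|v|\le R$. By \eqref{eq:aper},
$$|B^{-n-m}(Y'_2-Y'_1)|\le1 .$$
So on $\mathcal A$, the pair $(Y'_{(n)},Y_{(n+L)})$ leaves $C$ choices for $Y'_{(n+m)}$. Off $\mathcal A$ it leaves $Ce^{m\ell(Q)}$. By \eqref{eq:choices}, for all large $n$,
$$H(Y'_{(n+m)}\,|\,Y'_{(n)},Y_{(n+L)})\le C,$$
with $C$ independent of $m$ and $L$. Apply this at the levels $n-m,n-2m,\dots$ and use the chain rule. Since $Y_{(n+L)}$ leaves $C$ choices for each coarser $Y_{(i)}$, we get
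$$H(Y'_{(n)}|Y_{(n+L)})\le Cn/m+O_m(1).$$
It remains to take $m$ large.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

Assume (S). Let $K$ be the set of $v\in F$ that are orthogonal to every $t\in M$ with $t\not\perp F$ and $c_t\ne0$ in $Q\otimes\mathbb C$. Since $c_{Tt}=Bc_t$, the subspace $K$ is $A$-invariant. By Lemma \ref{lem:pairs}, $(K,N)$ is a Lipschitz pair, and $Z(\omega,x)$ depends on $x$ only modulo $K$.

\subsection{Recovering the point from stable translates}
\begin{lemma}\label{lem:G}
For every $\eps>0$ there are $\delta>0$, a set $\mathcal E\subset\Omega$ of measure greater than $1-\eps$, and a map $G:\Omega\times F\to Q^p$ with the following properties. Each component of $G$ is a finite linear combination of cocycles $Z(\omega+\theta,x)$ with $\theta$ stable, and
$$|G(\omega,v)|\ge\delta\dist(v,K)\qquad\text{for }\omega\in\mathcal E,\ v\in F,\ |v|\le\delta .$$
\end{lemma}

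\begin{proof}
For each $t\in M\setminus\{0\}$ choose $\theta^t$ and $j_t$ as in (S). The group $\Theta$ generated by the $\theta^t$ is countable and consists of stable points. It is dense, since no non-trivial character vanishes on it.

Let $G_t=\Delta_{\theta^t}^{j_t}Z$, with differences taken in the variable $\omega$. This is the series \eqref{eq:Z} with $\phi$ replaced by $\Delta_{\theta^t_n}^{j_t}\phi$ in the $n$-th term. The Lipschitz constants in $x$ of the terms are summable, by (S) for $n\ge0$ and by \eqref{eq:rough} for $n<0$. By Rademacher's theorem, for almost every $\omega$ every term is differentiable at $x=0$. Hence so is the sum. Its derivative $L_t(\omega):F\to Q$ is a bounded measurable function of $\omega$.

The subspace
$$K(\omega)=\bigcap_t\bigcap_{\theta\in\Theta}\ker L_t(\omega+\theta)$$
contains $K$, and is unchanged when $\omega$ is translated by $\Theta$. A dense subgroup acts ergodically, so $K(\omega)$ is almost everywhere a fixed subspace $K'$. Let $v\in K'$ and $t\not\perp F$. Then $L_t(\cdot)v=0$ almost everywhere. By \eqref{eq:Fourier}, the Fourier coefficient of this function at $t$ is
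$$2\pi i\,(t\cdot v)\,\big(e(\theta^t(t))-1\big)^{j_t}c_t .$$
So $(t\cdot v)c_t=0$. This proves $K'=K$.

Consequently there is a finite set of pairs $(t,\theta)$ whose kernels intersect in $K$ for all $\omega$ outside a set of measure $\eps/2$. Let $G$ have the corresponding components $G_t(\omega+\theta,x)$. For those $\omega$, the map $G(\omega,\cdot)$ is defined on $F/K$, vanishes at $0$, and has an injective derivative there. So the inequality holds with some $\delta(\omega)>0$. Let $\mathcal E$ be the set where it holds with a fixed small $\delta$.
\end{proof}

\subsection{Proof of Theorem A}
We use induction on $\dim Q$. The case $Q=0$ is trivial. Let $V=N'/N$ be the subspace of Lemma \ref{lem:Psi}. If $V\ne0$, apply the induction hypothesis to $N'$. Together with Proposition \ref{prop:sat}, it gives a Lipschitz pair $(K',U)$ with $K'\subset F$, $U\supset N'$ and
$$\fh(Q)\ge\ell(N'/N)+\ell(F/K')+\ell(U/N')=\ell(F/K')+\ell(U/N).$$

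Suppose now that $V=0$. We show that $\fh(Q)\ge\ell(F/K)$, so that the pair $(K,N)$ works. Fix $\kappa\in(0,1)$ such that $\|A^q\|\,\|B^n\|\le C$ for $q=\lfloor\kappa n\rfloor$ and all $n$. Let $\bar X$ be the image of $X$ in $F/K$. Given $\eps>0$, take $G,\mathcal E,\delta$ from Lemma \ref{lem:G}, and let $\Theta_0$ be the finite set of stable points that occur in $G$.

The cells $Z(\omega+\theta,X)_{(n)}$, $\theta\in\Theta_0$, determine $G(\omega,X)$ with error at most $C_\eps\|B^n\|$. Suppose that $x$ and $x'$ give the same cells, that $\omega+x\in\mathcal E$, and that $|x'-x|\le\delta$. Since $G(\omega,x')-G(\omega,x)=G(\omega+x,x'-x)$, we get $\dist(x'-x,K)\le C_\eps\|B^n\|$. Therefore, on the event $\omega+X\in\mathcal E$, these cells leave $C_\eps$ choices for $\bar X_{(q)}$. The complementary event has probability less than $\eps$, and $\bar X_{(q)}$ has at most $Ce^{q\ell(F)}$ values in all.

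Now use \eqref{eq:choices}, and apply Proposition \ref{prop:inv} to each $\theta\in\Theta_0$ with $\eps/\#\Theta_0$ in place of $\eps$. We find $L$ such that, for large $n$,
$$H(\bar X_{(q)}\,|\,Y_{(n+L)})\le C\eps n,$$
where $C$ does not depend on $\eps$. Since $\bar X$ has a bounded density, $H(\bar X_{(q)})\ge q\ell(F/K)-C$. Also $X_{(q)}$ leaves $C$ choices for $\bar X_{(q)}$. By the symmetry of mutual information and Lemma \ref{lem:super},
\begin{align*}
H_{n+L}&=H(\bar X_{(q)})-H(\bar X_{(q)}|Y_{(n+L)})+H(Y_{(n+L)}|\bar X_{(q)})\\
&\ge q\ell(F/K)-C\eps n+H_{n+L-q}-o(n).
\end{align*}
Divide by $n$ and let $n\to\infty$. This gives $\kappa\fh(Q)\ge\kappa\ell(F/K)-C\eps$, and $\eps$ is arbitrary. \qed

\section{Proof of Theorem B}\label{sec:B}

Let $E_\chi$ be the $A$-invariant complement of $F_\chi$. Put $k_0=\dim E_0$ and $g(\chi)=\ell(F_0/F_\chi)+h(\chi)$. Since $\int_0^\infty\ell(F_0/F_\chi)\chi^{-2}d\chi=\dim F_0$,
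\begin{equation}\label{eq:Dg}
D=k_0+\int_0^\infty g(\chi)\chi^{-2}d\chi .
\end{equation}
List the positive numbers among the logarithms of the moduli of the eigenvalues of $A$ and $B^{-1}$ as $\chi_1>\dots>\chi_p$. Put $\chi_0=\infty$ and $\chi_{p+1}=0$. On $[\chi_{i+1},\chi_i)$, the spaces $F_\chi$ and $N_\chi$ take constant values $F^i$ and $N^i$. The function $g$ is constant there, and it vanishes for $i=p$. Throughout this section $r=e^{-s}$ is small.

\subsection{The upper bound}
\begin{lemma}\label{lem:nested}
One can choose minimizers $(K_i,U_i)$ in \eqref{eq:h} for $(F^i,N^i)$, $0\le i\le p$, so that $K_i\subset K_{i+1}$ and $U_i\subset U_{i+1}$.
\end{lemma}

\begin{proof}
Sums and intersections of Lipschitz pairs are Lipschitz pairs. A minimizer is a competing pair that maximizes $\ell(K)-\ell(U)$. Let $(K,U)$ be a minimizer for $i$, and $(K',U')$ one for $i+1$. Their intersection competes for $i$, and their sum competes for $i+1$. The values of $\ell(K)-\ell(U)$ at the sum and at the intersection add up to its values at the two pairs. So the sum is a minimizer for $i+1$, and we proceed inductively.
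\end{proof}

Note that $K_0=0$, $U_0=0$, $K_p=F_0$ and $U_p=N^p=\R^d$. Let $n_0=0$ and $n_i=\lfloor s/\chi_i\rfloor$. Write $\Ball(E)$ for the unit ball of $E$. Call a quantity or a set \emph{small} if its size is at most $Cs^Cr$.

The convex body
$$\mathcal D=r\,\Ball(E_0)+\sum_{i=1}^pA^{-n_i}\Ball(K_i)$$
is small, because $K_i\subset F^i$. Using a basis adapted to the flag $(K_i)$, we see that its volume is at least $c\,r^{k_0}\exp(-\sum_in_i\ell(K_i/K_{i-1}))$. By summation by parts, $I$ is covered by at most
\begin{equation}\label{eq:xcount}
C\exp\Big(k_0s+\sum_{i=0}^{p-1}(n_{i+1}-n_i)\,\ell(F_0/K_i)\Big)
\end{equation}
translates of $\mathcal D$.

We next bound the increments of $W$ along the summands of $\mathcal D$. Along $E_0$, the map $W$ is Lipschitz. Let $v\in A^{-n_i}\Ball(K_i)$, and split $\R^d$ into $N^i$ and its invariant complement. The $N^i$-component of $W(x+v)-W(x)$ is at most
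$$C\sum_{j\ge0}\|B^j\|_{N^i}\min\{1,|A^jv|\}.$$
This is small, since $B$ on $N^i$ and $A^{-1}$ on $F^i$ have spectral radius at most $e^{-\chi_i}$. Modulo $N^i$, the increment is $B^{n_i}Z(\tau^{n_i}x,A^{n_i}v)+O(|v|)$. Here the value of $Z$ is bounded, and lies in $U_i/N^i$ by Lemma \ref{lem:pairs}. It follows that, for every $x$,
$$W(x+\mathcal D)\subset W(x)+C\sum_{i=1}^pB^{n_i}\Ball(U_i)+\text{a small ball}.$$

The set $B^{n_i}\Ball(N^i)$ is small. Split $U_i$ into $N^i$ and its invariant complement, and compare volumes in the complement. We find that, for $i<p$, the set $B^{n_i}\Ball(U_i)$ is covered by $C\exp((n_{i+1}-n_i)\ell(U_i/N^i))$ translates of the sum of $B^{n_{i+1}}\Ball(U_{i+1})$ and a small ball. This uses $U_i\subset U_{i+1}$. The last set $B^{n_p}\Ball(U_p)$ is small. Applying this for $i=1,\dots,p-1$ in turn, we cover $W(x+\mathcal D)$ by
$$C\exp\Big(\sum_{i=0}^{p-1}(n_{i+1}-n_i)\,\ell(U_i/N^i)\Big)$$
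small balls. Multiply by \eqref{eq:xcount}, and note that $\ell(F_0/K_i)+\ell(U_i/N^i)$ is the value of $g$ on $[\chi_{i+1},\chi_i)$. By \eqref{eq:Dg}, the graph is covered by $e^{Ds+O(\log s)}$ balls of radius $r$. Thus $\overline{\dim}_B\graph W\le D$.

\subsection{The lower bound}
For $\chi>0$ we use the cocycle with $F=F_\chi$ and $Q=\R^d/N_\chi$. Given $R\ge1$ and $m\ge1$, put
$$P_\chi(\omega)=\Leb_F\{v\in F:\ |v|\le R,\ |B^{-m}Z(\omega,v)|\le R\}.$$
This function is positive, bounded and upper semicontinuous. (If $F=0$, it equals $1$.)

\begin{lemma}\label{lem:P}
$\int-\log P_\chi\,d\omega\ge H_m-C_R$, with $C_R$ independent of $m$.
\end{lemma}

\begin{proof}
Fix $\omega$. Let $\nu$ be the image under $B^{-m}Z(\omega,\cdot)$ of Lebesgue measure on the $R$-neighbourhood of $\mathcal C$. For a unit cube $J\subset Q$, let $J^*$ be its closed $R$-neighbourhood, and let $q(J)$ be the probability that $Y_{(m)}=J$. By \eqref{eq:coc}, $P_\chi(\omega+X)\le\nu(J^*)$ when $Y_{(m)}=J$. Jensen's inequality gives
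$$\sum_Jq(J)\log\frac{\nu(J^*)}{q(J)}\le\log\sum_J\nu(J^*)\le C_R .$$
Integrate over $\omega$, and note that $\omega+X$ is Haar distributed.
\end{proof}

Fix $0<\eta<\chi_p$. In what follows, $C$ and $R$ depend on $\eta$ but not on $m$ or $r$; the value of $R$ is fixed in the Claim below. Let $\eps>0$. By the hypothesis of Theorem B and Lemma \ref{lem:P}, for all large $m$ there are continuous functions $\psi_\chi$ on $\Omega$, depending only on the pair $(F_\chi,N_\chi)$, with
$$\psi_\chi\le-\log P_\chi,\qquad\int\psi_\chi\,d\omega\ge m(h(\chi)-\eps).$$
By Lemma \ref{lem:equi} and Egorov's theorem, there is a set $E\subset I$, of measure as close to that of $I$ as we wish, on which the averages of each $\psi_\chi$ along $(\tau^{mj}x)_j$ converge uniformly to $\int\psi_\chi$.

Let $\Sigma$ be the set of $x\in E$ such that $(x,W(x))$ lies in a given ball of radius $r$. Put
$$J=\Big\lfloor\frac{s}{2\eta m}\Big\rfloor,\qquad\chi(j)=\frac{s}{(j+1)m}-\eta\ \ge\eta\qquad(0\le j<J).$$
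Let $x^+$ be the component of $x$ in $F_0$ along $E_0$. Call $[A^{mj}x^+]$ the \emph{$j$-th label} of $x$.

\begin{claim}
Let $x\in\Sigma$, $j<J$ and $\chi=\chi(j)$. The points of $\Sigma$ with the same $j$-th label as $x$ have at most $C\exp\big(m\ell(F_\chi)-\psi_\chi(\tau^{mj}x)\big)$ different $(j+1)$-th labels.
\end{claim}

\begin{proof}
Let $x'$ be such a point, and put $n=(j+1)m$. Write $x'-x=v+w$ with $v\in F_\chi$ and $w\in E_\chi$. Then $|v|,|w|\le Cr$ and $|A^{mj}v|\le C$. For $i\ge0$ we have
$$\|A^i\|_{E_\chi},\ \|B^{-i}\|_Q\le Ce^{(\chi+\eta/2)i},\qquad\text{while}\quad r=e^{-(\chi+\eta)n}.$$
Hence $|A^nw|\le C$, and in $Q$,
$$\big|B^{-n}(W(x')-W(x+v))\big|\le C\sum_{i<n}\|B^{i-n}\|_Q\,|A^iw|+C\sum_{i\ge n}\|B^{i-n}\|_Q\le C .$$
Together with $|W(x')-W(x)|\le2r$ and \eqref{eq:ZW}, this gives $|B^{-n}Z(x,v)|\le C$. So $\tilde v=A^{mj}v$ satisfies
$$|\tilde v|\le C,\qquad|B^{-m}Z(\tau^{mj}x,\tilde v)|\le C .$$
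By \eqref{eq:zoom}, the same two inequalities hold on the whole cell $A^{-m}[A^m\tilde v]$, with a larger constant. We take this constant to be $R$. The cell has volume $e^{-m\ell(F_\chi)}$. Therefore $[A^nv]=[A^m\tilde v]$ takes at most $e^{m\ell(F_\chi)}P_\chi(\tau^{mj}x)$ values. Since $|A^nw|\le C$, each of them is compatible with at most $C$ labels of $x'$ at level $j+1$.
\end{proof}

The sequences of labels, from level $0$ to level $J$, of the points of $\Sigma$ form at most $C$ trees. Descend a tree by choosing a child uniformly at random at each vertex. The leaf of $x$ is reached with probability at least the reciprocal of the product of the bounds in the Claim. So the number of leaves is at most $C$ times the supremum of these products. The points of $\Sigma$ at one leaf have Lebesgue measure at most $Cr^{k_0}e^{-mJ\ell(F_0)}$. Hence
$$\log\Leb(\Sigma)\le-k_0s+C(J+1)-\inf_{x\in\Sigma}\sum_{j<J}\Big(m\ell(F_0/F_{\chi(j)})+\psi_{\chi(j)}(\tau^{mj}x)\Big).$$
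The range of $j$ splits into at most $p+1$ intervals on which $(F_{\chi(j)},N_{\chi(j)})$ is constant. By uniform convergence on $E$, the last sum is at least
$$\sum_{j<J}m\big(g(\chi(j))-\eps\big)-o(s)\ \ge\ s\int_0^\infty\frac{g(\chi)}{(\chi+\eta)^2}\,d\chi-\frac{\eps s}{2\eta}-o(s).$$
Also $CJ\le Cs/(2\eta m)$. Given $\gamma>0$, choose $\eta$ small, then $\eps$ small, then $m$ large. By \eqref{eq:Dg}, we get $\Leb(\Sigma)\le r^{D-\gamma}$ for all balls of sufficiently small radius $r$. By the Besicovitch density theorem, the lower local dimension of $\mu$ is at least $D-\gamma$ at almost every point over $E$. Let $E$ exhaust $I$ and let $\gamma\to0$. \qed

\section{Proof of Main Theorem 2(ii)}\label{sec:example}

We start from a product $\phi_0$ of two devil's staircases, one in each eigendirection. It is only H\"older, and it is locally constant almost everywhere, which makes the dimension drop. We then move each Littlewood--Paley piece of $\phi_0$ along the dynamics until its two frequencies are equal. This gains almost $1-\alpha$ derivatives. It changes the series only by a function that is smooth on an open set of full measure.

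By periodicity we work on $\Omega=\T^2$, where $\tau=A$. The box dimension estimate below is uniform in the position, so it applies over any cube. Let $e_u,e_s$ be unit eigenvectors for $b$ and $1/b$. Write $W_f=\sum_{n\ge0}\lambda^nf\circ A^n$. We may assume $1<r<2-\alpha$. Fix $\delta<1$ with $2\delta>r+\alpha$; then $\delta>\alpha$.

\subsection{The staircase}
We use a standard construction of non-dense orbits (compare \cite{Urb}). Take $m$ so large that $\lfloor b^m\rfloor-3m\ge b^{\delta m}$. Choose an open ball $O=B(z,2\rho)$ that misses the segments $[0,1]e_u$ and $[0,1]e_s$. Take $\rho$ so small that each stable or unstable segment of length at most $b^m$ meets $O$ in at most one interval, of length at most $b^{-m}$.

Let $\Sigma$ be an unstable segment of length one, and cut $\lfloor b^m\rfloor$ unit segments from $A^m\Sigma$. At most $3m$ of them contain a point $A^mx$ such that $x\in\Sigma$ and $A^jx\in O$ for some $0\le j<m$. Keep $\lfloor b^m\rfloor-3m$ of the others and iterate, starting from $\Sigma=[0,1]e_u$. We obtain a compact set $C_u\subset[0,1]$ such that the full orbit of each $\xi e_u$, $\xi\in C_u$, avoids $O$. Its natural probability measure $\nu$ satisfies $\nu(J)\le C|J|^\delta$ for all intervals $J$. The function
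$$p(\xi)=\min\{\nu(-\infty,\xi],\ \nu(\xi,\infty)\}$$
is non-negative, non-zero, $\delta$-H\"older, supported in $[0,1]$, and locally constant off $C_u$. Define $C_s$ and $q$ in the same way from $A^{-1}$ and $e_s$.

Let $O'=B(z,\rho)$, and fix a small $\eps>0$. Let $\Lambda$ be the set of points whose orbit avoids $O'$ throughout the time interval $[0,L]$, or throughout $[-L,0]$. By ergodicity we can choose $L$ so that $\Lambda$ has measure less than $\eps$. Then choose $n_1$ large, so that $2b^{-n_1}\le\rho/2$ and the closed set
$$\mathcal B=\Lambda\cup\bigcup_{|n|\le L}A^n\mathcal R,\qquad\mathcal R=\{\xi e_u+\zeta e_s:\ 0\le\xi,\zeta\le b^{-n_1}\},$$
has measure less than $2\eps$. Rescale $C_u,C_s,p,q$ by the factor $b^{-n_1}$, keeping the same names. The orbits still avoid $O$. Define
$$\phi_0(\xi e_u+\zeta e_s)=p(\xi)q(\zeta)$$
on $\mathcal R$, and $\phi_0=0$ elsewhere.

Fix $n_0$ with $b^{-n_0}\le\rho/2$. For $x=\xi e_u+\zeta e_s$ with $|\xi|,|\zeta|\le\rho/2$, comparison with the orbit of the nearest Cantor point gives
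\begin{equation}\label{eq:shadow}
\begin{split}
\dist(\xi,C_u)\le b^{-i}&\ \Longrightarrow\ A^nx\notin O'\quad\text{for }0\le n\le i-n_0,\\
\dist(\zeta,C_s)\le b^{-j}&\ \Longrightarrow\ A^{-n}x\notin O'\quad\text{for }0\le n\le j-n_0.
\end{split}
\end{equation}

\subsection{Smoothing the staircase}
Take differences of mollifications of $p$ at successive scales $b^{-i-1}$. This gives $p=\sum_{i\ge n_1}p_i$ with $\|p_i^{(l)}\|_\infty\le C_lb^{i(l-\delta)}$. Each $p_i$ is supported in $\{|\xi|\le2b^{-n_1}\}$, and for $i>n_1$ it is supported within $b^{-i}$ of $C_u$. Decompose $q=\sum_{j\ge n_1}q_j$ in the same way. Let $f_{ij}(\xi e_u+\zeta e_s)=p_i(\xi)q_j(\zeta)$, extended by zero, and set
$$\phi=\sum_{i,j\ge n_1}\lambda^{n_{ij}}f_{ij}\circ A^{n_{ij}},\qquad n_{ij}=\lfloor(j-i)/2\rfloor .$$
The $(i,j)$ term has amplitude $O(b^{(i+j)(\alpha/2-\delta)})$. A derivative in either eigendirection costs a factor $O(b^{(i+j)/2})$. By interpolation, its $C^r$ norm is $O(b^{(i+j)(r+\alpha-2\delta)/2})$. This is summable, so $\phi\in C^r$.

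We have $W_\phi=W_{\phi_0}+u$, where $u$ is a sum of terms $\pm\lambda^nf_{ij}\circ A^n$ with $n$ between $0$ and $n_{ij}$. Suppose that such a term is non-zero at $x$, and that $i+j$ is large. Apply \eqref{eq:shadow} to $A^nx$. If $j\ge i$, the backward orbit of $x$ avoids $O'$ for $(i+j)/2-n_0-1$ steps. If $i>j$, the forward orbit does. Therefore:
\begin{equation}\label{eq:u}
u\text{ is smooth near each point whose forward and backward orbits both meet }O'.
\end{equation}

\subsection{The box dimension}
Fix $\alpha<\delta'<\delta$. For $f\in C^{\delta'}$, the series \eqref{eq:Z} defines a cocycle $Z_f$ along $F=\R e_u$. It depends linearly and continuously on $f$, and $Z_{\lambda f\circ A}=Z_f$. The series defining $\phi$, and the series $\phi_0=\sum f_{ij}$, converge in $C^{\delta'}$. Hence $Z_\phi=Z_{\phi_0}$.

Since $\phi_0\ge0$ and $\phi_0(0)=0$, we have $Z_\phi(0,v)\ge\phi_0(v)$. This is positive for some $v\in F$, because the unstable line is dense. The translation flow along $F$ is minimal. So there are $L',c>0$ such that, for every $\omega$, the function $Z_\phi(\omega,\cdot)$ oscillates by at least $c$ on $\{|v|\le L'\}$. By \eqref{eq:coc} and \eqref{eq:ZW}, $W_\phi$ oscillates by at least $c\lambda^n-O(b^{-n})$ on every unstable segment of length $2L'b^{-n}$. As $W_\phi$ is $\alpha$-H\"older, its graph has box dimension $3-\alpha$.

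\subsection{The Hausdorff dimension}
Let $\mathcal G$ be the set of points whose forward and backward orbits both visit $\mathcal B$ with upper frequency less than $3\eps$. We use the large deviation theorem for hyperbolic toral automorphisms \cite{You}. It says that, for continuous $\psi$ and $\eta>0$, the set where $|\frac1n\sum_{j<n}\psi\circ A^j-\int\psi|>\eta$ has measure at most $Ce^{-cn}$, for some $c>0$.

Take a continuous $\psi\ge1_{\mathcal B}$ with $\int\psi<2\eps$. The $n$-th average of $\psi$ changes by less than $\eps/4$ on squares of side $c'b^{-n}$, if $c'$ is small. So the set where it exceeds $2.9\eps$ is covered by $Cb^{2n}e^{-cn}$ such squares. The same holds for $A^{-1}$. Thus $\dim_H(\T^2\setminus\mathcal G)<2$. Since $W_\phi$ is $\alpha$-H\"older, its graph over $\T^2\setminus\mathcal G$ has Hausdorff dimension at most $\dim_H(\T^2\setminus\mathcal G)+1-\alpha<3-\alpha$.

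Now let $x\in\mathcal G$. Its orbit visits $O'$ infinitely often in both directions of time, since otherwise it would visit $\Lambda$ with frequency one. An \emph{excursion} is a maximal interval of times at which the orbit is outside $O'$. Call it \emph{active} if the orbit meets $\mathcal R$ during it. The values $\phi_0(A^nx)$ vanish outside active excursions. Moreover, each time $n$ in an active excursion is a visit to $\mathcal B$. Indeed, if $A^nx\notin\Lambda$, the whole excursion lies within $L$ steps of $n$.

Consider an excursion of length $l$, and a time $n$ in it with $A^nx=\xi e_u+\zeta e_s\in\mathcal R$. By \eqref{eq:shadow}, $\xi$ and $\zeta$ are further than $b^{-l-n_0}$ from $C_u$ and $C_s$. So $\phi_0$ is constant on a ball of radius $cb^{-l}$ around $A^nx$. It follows that two excursions of length $l$ whose starting points are within $c'b^{-2l}$ of each other give the same word of values of $\phi_0$. There are thus at most $e^{C_1l}$ such words, where $C_1$ depends only on $A$ and $\rho$.

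In particular the initial part of the series $W_{\phi_0}(x)$, up to the first visit to $O'$, has only countably many possibilities. Fix one of them. For large $n$, the orbit visits $\mathcal B$ fewer than $6\eps n$ times in $[0,2n)$. So the remaining active excursions that start before time $n$ lie in $[0,2n)$ and have total length at most $6\eps n$. Their positions and words can be chosen in at most $e^{\eps'n}$ ways, where $\eps'\to0$ as $\eps\to0$. Each choice determines $W_{\phi_0}(x)$ with error $O(\lambda^n)$. Hence
$$\dim_HW_{\phi_0}(\mathcal G)\le\eps'':=\eps'/\log(1/\lambda).$$
The graph of $W_{\phi_0}$ over $\mathcal G$ lies in $\T^2\times W_{\phi_0}(\mathcal G)$, so it has Hausdorff dimension at most $2+\eps''$. By \eqref{eq:u}, it is locally bi-Lipschitz equivalent to the graph of $W_\phi$ over $\mathcal G$, and the latter carries $\mu$. For small $\eps$ we have $\eps''<1-\alpha$. Both parts of the graph of $W_\phi$ then have Hausdorff dimension less than $3-\alpha$, and $\eps''$ is as small as we wish. \qed

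\end{document}
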